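\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\oo}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\rb}{\bar\rho}
\newcommand{\ppi}{\tilde\pi}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{An integral version of Waldspurger's formula}
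\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Waldspurger's formula, as given by Baruch and Mao, writes the square of a Fourier coefficient of a half integral weight form as a central $L$-value times a ratio of Petersson norms. For a newform of weight $2$ and odd square free level, we determine this ratio up to a $p$-adic unit at every good, ordinary, non-Eisenstein prime $p\ge5$. A mild local condition is needed for the members of the Waldspurger packet other than Kohnen's form. The main step is to prove that some quadratic twist has trivial $p$-Selmer group. For higher weights and non-ordinary primes we deduce the same results from the Bloch--Kato formula.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we refine Waldspurger's formula to an identity of $p$-adic valuations in which no Petersson norm appears. The main theorem of Baruch and Mao \cite[Theorem 4.1]{BM} computes the Fourier coefficients of a half integral weight form of norm one. In arithmetic one scales the form differently, so that its coefficients are integral and have no common factor. Their formula then contains an unknown constant. We compute its valuation.

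\subsection{The constant in Waldspurger's formula}

Let $f$ be a newform of weight $2k$ and odd square free level $N$, with Atkin--Lehner eigenvalues $w_\ell$. Let $S$ be a set of primes dividing $N$. Denote by $\Delta_S$ the set of fundamental discriminants $D$ of sign $(-1)^{k+|S|}$ such that, for $\ell\mid N$, we have $\chi_D(\ell)=-w_\ell$ exactly when $\ell\in S$. In classical terms the theorem of Baruch and Mao provides a form $g_S=\sum c(n)e^{2\pi inz}$ of weight $k+1/2$ with
\begin{equation}\label{E:BM}
\frac{|c(|D|)|^2}{\langle g_S,g_S\rangle}
=2^{\nu}\prod_{\ell\in S}\frac{\ell}{\ell+1}\cdot
\frac{(k-1)!}{\pi^k}|D|^{k-1/2}\frac{L(f,D,k)}{\langle f,f\rangle},
\qquad D\in\Delta_S
\end{equation}
\cite[Theorem 10.1]{BM}. Here $\nu$ counts the primes dividing $N$ but not $D$. The case $S=\emptyset$ is due to Kohnen and Zagier \cite{KZ}, \cite{Ko}.

Let $v$ be a $p$-adic valuation, and scale $g_S$ so that $\min_n v(c(n))=0$. Let $\LL(f,D)$ be the central value divided by the canonical period of $f$. Formula (\ref{E:BM}) leads to
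\begin{equation}\label{E:delta}
2v(c(|D|))=v(\LL(f,D))-\delta_S
\end{equation}
with a constant $\delta_S$. It does not say what $\delta_S$ is.

\subsection{The integral formula}

Let $k=1$, and let $p\ge 5$ be good, ordinary and non-Eisenstein. We prove (Theorem~\ref{T:main}) that
$$\delta_\emptyset=0,\qquad\text{and more generally}\qquad \delta_S=\sum_{\ell\in S}e_\ell,$$
where $e_\ell$ is the Tamagawa exponent at $\ell$. The second equality is proved under a local condition at the primes $\ell\in S$ with $\ell\equiv1\bmod p$. Equivalently, for $D$ prime to $Np$, the number $c(|D|)^2$ generates the Fitting ideal of the Selmer group of $f\otimes\chi_D$.

The content is a nonvanishing theorem modulo a \emph{given} prime. For example, a semistable elliptic curve over $\Q$ has, for every good ordinary $p\ge11$, infinitely many quadratic twists whose algebraic central value is prime to $p$ (Corollary~\ref{C:curve}).

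\subsection{Earlier work}

The formula goes back to Waldspurger \cite{W1}. The version in \cite{BM} was extended to all number fields by Qiu \cite{Q} and by Chai and Qi \cite{CQ}. Lapid and Mao \cite{LM} treat metaplectic groups of higher rank. These are identities of complex numbers, normalized by Petersson norms.

The integral question was studied by Prasanna. In \cite{P1} he proved that the theta correspondence preserves $p$-integrality, and deduced the integrality of period ratios under a hypothesis of nonvanishing modulo $p$. In \cite{P2} he related the $\delta_S$ for different $S$, in connection with a question of Kolyvagin on the indivisibility of twisted central values. Ono and Skinner \cite{OS} and Bruinier \cite{Br} proved that many coefficients $c(|D|)$ are $p$-adic units. Their results pass to central values only after finitely many primes, depending on $f$, are discarded, namely those dividing the constant. To our knowledge it was not known that there is no such prime among the good ordinary non-Eisenstein $p\ge5$.

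\subsection{The role of congruences}

Suppose that no twist in a given family has trivial Selmer group. Choose a twist $D_0$ whose Selmer group modulo $p$ is as small as possible. We replace $f$ by a congruent newform $h$, ramified at one more prime $q$ of Taylor--Wiles type \cite{TW}, and compare two facts.

First, the half integral weight form of $h$ descends modulo $p$ to a level independent of $q$. So the least valuation of a twisted central value of $h$ is attained on a finite list $D_1,\dots,D_s$ which is independent of $q$ and omits $D_0$. Second, the Cassels--Tate pairings of finitely many twists of $h$ are governed by the Frobenius at $q$. We choose $q$ so that the pairing is nondegenerate for $D_0$ and zero for $D_1,\dots,D_s$. The two facts are incompatible with the $p$-part of the Birch and Swinnerton-Dyer formula for $h$.

We construct $h$ by Ramakrishna's method \cite{R}, \cite{T}. The idea of applying the rank zero formula to a congruent form is used by W.~Zhang \cite{Z}. For Cassels--Tate pairings governed by Frobenius elements in the case $p=2$, see Smith \cite{Sm}.

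\medskip
{\bf Structure of the paper}: In \S\ref{S:def} we define the two invariants to be compared, and in \S\ref{S:known} we recall the results on central values that we use. The theorems are stated in \S\ref{S:main}. The two facts above are established in \S\ref{S:modp} and \S\ref{S:deform}, and combined in \S\ref{S:proof}.

\medskip
{\bf Notations and background}: Throughout, $k\ge1$ and $p\ge2k+3$ is prime. We fix an isomorphism $\mathbb C\cong\overline\Q_p$ and let $v$ be the valuation with $v(p)=1$. A newform is normalized, of weight $2k$, trivial character and level prime to $p$. We count $1$ as a fundamental discriminant.

We write $G$ for the absolute Galois group of $\Q$, and $G_\ell\supset I_\ell$ for decomposition and inertia groups. The $p$-adic cyclotomic character is $\epsilon$, and $\omega$ is its reduction. For a newform $h$ of level $N_h$, let $\rho_h:G\to GL_2(\oo)$ be the Tate twist of its Galois representation with determinant $\epsilon$. Here $\oo$ is the ring of integers of a large enough finite extension of $\Q_p$, with uniformizer $\varpi$. The reduction $\rb_h$ is always assumed irreducible, and $\rb=\rb_f$.

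Put $n(x)=\mat1x01$, $\bar n(x)=\mat10x1$ and $m(a)=\mat a00{a^{-1}}$. Unipotent elements are lifted canonically to the double cover $\widetilde{SL}_2(\Q_\ell)$. We use the dictionary of \cite[\S9]{BM} between classical and adelic forms, with the additive character $\psi$ fixed there. The $n$-th Fourier coefficient of a form $g$ is $a_n(g)$, and $v(g)=\min_n v(a_n(g))$.

\section{Definition of two invariants}\label{S:def}

\subsection{The algebraic central value}

Let $\Omega_h^\pm$ be the canonical periods of $h$ \cite{V}. Thus the $\pm$ part of the cohomology class of $h(z)(zX+Y)^{2k-2}dz$, divided by $\Omega_h^\pm$, is $p$-integral and primitive. Put
$$\LL(h,D)=\frac{(k-1)!\,|D|^{k-1/2}L(h,D,k)}{\pi^k\,\Omega_h^\pm},\qquad \pm=(-1)^{k-1}\mathrm{sgn}\,D.$$

\subsection{The Selmer group}

Let $D$ be a fundamental discriminant prime to $pN_h$, and let $A=(\rho_h\otimes\chi_D)\otimes\Q_p/\Z_p$. Let $\Sel(h,D)\subset H^1(G,A)$ be the Selmer group of Bloch and Kato \cite{BK}. For $k=1$ it is the usual one. Put
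$$\lambda(h,D)=v(\varpi)\,\mathrm{length}_\oo\Sel(h,D),\qquad
t_\ell(h,D)=v(\varpi)\,\mathrm{length}_\oo\, A^{I_\ell}/(\Fr_\ell-1)$$
for $\ell\ne p$. These do not depend on $\oo$.

We have $t_\ell(h,D)=0$ if $\ell\nmid N_h$. If $\ell\,\|\,N_h$, let $e_\ell$ be the largest value $v(\varpi^j)$ such that $\rho_h$ is unramified at $\ell$ modulo $\varpi^j$. Then $t_\ell(h,D)=e_\ell$ if $\chi_D(\ell)=-w_\ell$, and $t_\ell(h,D)=0$ otherwise.

When $\Sel(h,D)$ is finite, it carries a nondegenerate alternating pairing \cite{Fl}. Hence
\begin{equation}\label{E:parity}
\lambda(h,D)<\infty\ \Longrightarrow\ \dim_{\oo/\varpi}\Sel(h,D)[\varpi]\text{ is even.}
\end{equation}

\section{Results on central values}\label{S:known}

\subsection{Results of Waldspurger}

Let $\pi=\otimes\pi_\ell$ be the representation of $PGL_2$ attached to $h$. The local theta lift $\Theta(\pi_\ell)$ with respect to $\psi$ has a $\psi$-Whittaker model. If $\pi_\ell=\pi(\mu,\mu^{-1})$, then $\Theta(\pi_\ell)$ is the principal series $\ppi(\mu)$. It consists of the functions which transform on the left under a lift of $n(x)m(a)$ by $\mu(a)|a|$ times a Weil factor, the latter being a fourth root of unity.

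\begin{theorem}\label{T:W}
Let $\Sigma$ be a finite set of primes containing those dividing $2N_h$. Consider the square free $D>0$ that are squares in $\Z_\ell^\times$ for all $\ell\in\Sigma$.

1. If $h$ has root number $+1$, then $L(h,D,k)\ne0$ for some such $D$.

2. If $L(h,D,k)\neq0$ for some such $D$, then $\ppi=\otimes_{\ell\le\infty}\Theta(\pi_\ell)$ is cuspidal automorphic, and $\ppi_\infty$ is holomorphic of weight $k+1/2$.

3. Let $g\in\ppi$ be holomorphic of weight $k+1/2$, spherical outside $\Sigma$, and an eigenvector of the preimage of $m(\Z_\ell^\times)$ for $\ell\in\Sigma$. There is a constant $C$ such that for all such $D$
$$a_D(g)^2=C\,\zeta_D\,D^{k-1/2}L(h,D,k),$$
where $\zeta_D$ is a root of unity.
\end{theorem}

Parts 1 and 2 are in \cite{W2}; see also \cite{FH} and \cite[\S3]{BM}. Part 3 is \cite[Corollaire 2]{W1}.

\subsection{The forms $g_S$}\label{S:gS}

The following description is in \cite[\S8.3, \S10]{BM}. The form $g_S$ depends on the choice of an odd character of $(\Z/\ell)^\times$ for each $\ell\in S$, and is then unique up to a scalar. It is a pure tensor, spherical outside $2N$, and it lies in the Kohnen space. If $D$ is fundamental of sign $(-1)^{k+|S|}$ and $D\notin\Delta_S$, then $c(|D|)=0$. For $\ell\mid N$, $\ell\notin S$, the form is fixed by the Iwahori subgroup at $\ell$.

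For $\ell\in S$, the local component of $g_S$ lies in an odd Weil representation, on which the Whittaker functionals are point evaluations. It is the inverse of the chosen character, viewed as a function supported on $\Z_\ell^\times$. In particular $c(n)=0$ if $\ell\mid n$.

The form $g_S^*=\sum\overline{c(n)}e^{2\pi inz}$ belongs to the conjugate choice of characters. So its coefficients differ from those of $g_S$ by a constant factor and by roots of unity. Therefore
\begin{equation}\label{E:conj}
v(\overline{c(n)})-v(g_S^*)=v(c(n))-v(g_S).
\end{equation}

\subsection{The Bloch--Kato formula}

The Bloch--Kato conjecture predicts that, for $D$ prime to $pN_h$,
\begin{equation}\label{E:BK}
v(\LL(h,D))=\lambda(h,D)+\sum_{\ell\mid N_h}t_\ell(h,D).
\end{equation}
This includes the assertion that the two sides are infinite together.

\begin{theorem}[Kato, Skinner--Urban]\label{T:KSU}
Let $k=1$. Suppose that $h$ is ordinary at $p$, and that $\rb_h$ is irreducible and ramified at some $\ell\,\|\,N_h$. Then (\ref{E:BK}) holds.
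\end{theorem}

This is the specialization of the main conjecture for $h\otimes\chi_D$ \cite{Ka}, \cite{SU}; see \cite[Theorem A and \S3.2]{Sk}. There the period of $h\otimes\chi_D$ is used, but it agrees with ours up to a unit. Indeed, let $h^D$ be obtained from $h$ by deleting the coefficients of index not prime to $D$. As the Gauss sum of $\chi_D$ is a unit, each of $h^D$ and $h\otimes\chi_D$ is a $p$-integral combination of translates of the other. By Ihara's lemma, $h^D$ has the same canonical periods as $h$ \cite[\S\S4.4--4.5]{DDT}.

\section{Statement of the main results}\label{S:main}

\subsection{The integral version of Waldspurger's formula}

\begin{theorem}\label{T:main}
Let $f$ be a newform of weight $2$ and odd square free level $N$. Let $p\ge5$, $p\nmid N$, and suppose that $f$ is ordinary at $p$ and $\rb$ is irreducible. Let $S$ be a set of primes dividing $N$ such that $\rb|_{G_\ell}$ is not scalar for $\ell\in S$. Scale $g_S$ so that $v(g_S)=0$. Then:

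1. For all $D\in\Delta_S$,
$$2v(c(|D|))=v(\LL(f,D))-\sum_{\ell\in S}e_\ell.$$

2. For all $D\in\Delta_S$ prime to $Np$, we have $2v(c(|D|))=\lambda(f,D)$.

3. With $\pm=(-1)^{|S|+1}$,
$$v\Big(\Omega_f^\pm\frac{\langle g_S,g_S\rangle}{\langle f,f\rangle}\prod_{\ell\in S}\frac{\ell}{\ell+1}\Big)=v(g_S^*)-\sum_{\ell\in S}e_\ell.$$
\end{theorem}

The condition at $\ell\in S$ holds if $\ell\not\equiv1\bmod p$ or if $e_\ell=0$. For Kohnen's form $g_\emptyset$ there is no condition. That form can be taken real, and part 3 then says that $\langle g_\emptyset,g_\emptyset\rangle$ equals $\langle f,f\rangle/\Omega_f^-$ up to a $p$-adic unit.

\subsection{Twists with trivial Selmer group}

Now let $f$ be a newform of any weight $2k$ and any level $N$. Call a newform $h$ \emph{admissible} if $\rb_h\cong\rb\otimes\chi_D$ for some $D$ prime to $Np$, and $\ell\,\|\,N_h$ for each $\ell\,\|\,N$ at which $\rb$ is ramified. Consider the following conditions.

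\smallskip
(H1) For some finite field $\F$, the image of $\rb$ lies in $GL_2(\F)$ and contains $SL_2(\F)$. We then write $V=\F^2$ for the space of $\rb$.

(H2) If $\ell\mid N$ and $V^{G_\ell}\ne0$, then $\ell\,\|\,N$ and $V^{G_\ell}\ne V$.

(BK) Formula (\ref{E:BK}) holds for all admissible $h$.
\smallskip

By Theorem~\ref{T:KSU}, condition (BK) is true if $k=1$, $f$ is ordinary at $p$, and $\rb$ is ramified at some $\ell\,\|\,N$. Here we use that in weight $2$ ordinarity depends only on the residual representation.

For a finite set $\Sigma$ of primes which contains those dividing $2N$ but not $p$, let $\DD(\Sigma)$ be the set of square free $D>0$ that are prime to $p$ and are squares in $\Z_\ell^\times$ for all $\ell\in\Sigma$.

\begin{theorem}\label{T:selmer}
Assume (H1), (H2) and (BK), and let $f$ have root number $+1$. Then for every $\Sigma$ there are infinitely many $D\in\DD(\Sigma)$ with $\Sel(f,D)=0$.
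\end{theorem}

\begin{theorem}\label{T:general}
Let $f$ have weight $2k$ and odd square free level. Assume (H1) and (BK), and let $\rb|_{G_\ell}$ be non-scalar for $\ell\in S$. Then the conclusions of Theorem~\ref{T:main} hold, whether or not $f$ is ordinary.
\end{theorem}

\subsection{A consequence for elliptic curves}

\begin{corollary}\label{C:curve}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p\ge5$ and $E[p]$ irreducible. Suppose that $E$ is semistable, or more generally that $E[p]$ is ramified at some prime of multiplicative reduction. Then there are infinitely many $D$ such that the twist $E^D$ has trivial $p$-Selmer group and $L(E^D,1)/\Omega_{E^D}$ is a $p$-adic unit.
\end{corollary}

For semistable $E$ and $p\ge11$ the irreducibility is automatic, by Mazur's theorem.

\begin{remark}
One expects Theorem~\ref{T:main} to hold in higher weight and at non-ordinary primes. We prove this only under (BK); for results toward (BK) in that range see \cite{FW}. We do not treat $p<2k+3$, $p\mid N$, Eisenstein primes, or base fields other than $\Q$.
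\end{remark}

\section{Forms of half integral weight modulo $p$}\label{S:modp}

\subsection{The representation $\MM$}

Let $\mathcal S$ be the space of cusp forms of weight $k+1/2$ on congruence subgroups of level prime to $p$. It is a smooth genuine representation of $\widetilde{SL}_2(\Q_\ell)$ for each $\ell\ne p$. The minimum $v(g)$ exists for $g\in\mathcal S$, since the product of $g$ with Jacobi's theta series has integral weight.

The action preserves $v$. Indeed, by strong approximation a group element acts on a given $g$ as the slash operator of some matrix in $SL_2(\Z_{(p)})$, up to a root of unity. This matrix is a product of an element of $SL_2(\Z)$ and an upper triangular one. It therefore preserves $v(g^2)=2v(g)$, by the $q$-expansion principle \cite{Kz1}. So
$$\MM=\{g\in\mathcal S: v(g)\ge0\}/\{g\in\mathcal S:v(g)>0\}$$
is a smooth genuine representation over $\overline\F_p$. Its elements $\phi$ are determined by their coefficients $a_n(\phi)$. If $\phi$ is fixed by $n(\Z_\ell)$, then
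$$\phi^{(\ell^j)}=\ell^{-j}\sum_{x\bmod \ell^j}n(x/\ell^j)\phi\in\MM$$
is the subseries with exponents divisible by $\ell^j$.

For odd $\ell\neq p$, the cover splits over $K_\ell=SL_2(\Z_\ell)$. Let $J_\ell\subset K_\ell$ be the upper triangular Iwahori subgroup. For $8\mid M$ and $p\nmid M$, let $\MM(M)$ be the space of $\Gamma_1(M)$-invariants in $\MM$.

\begin{lemma}\label{L:basic}
1. $\MM(M)$ is finite dimensional.

2. If all exponents of $\phi\in\MM$ are divisible by $p$, then $\phi=0$.

3. If $\phi$ is fixed by $J_\ell$ and $\phi=\phi^{(\ell)}$, then $\phi=0$.
\end{lemma}

\begin{proof}
If $\phi\ne0$, then $\phi^2$ is a nonzero Katz modular form of weight $2k+1$ over $\overline\F_p$. If $\phi\in\MM(M)$, then $\phi^2$ descends to $X_1(M)$, so its order of vanishing at $\infty$ is bounded. This proves 1.

In case 2, the form $\phi^2$ is killed by the theta operator. That operator is injective in weights between $1$ and $p-2$ \cite{Kz2}.

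For 3, put $w(u)=n(u)\bar n(-1/u)n(u)$ and $d(u)=w(u)w(1)^{-1}$. Then $d(u)d(u')=(u,u')_\ell\,d(uu')$, where $(\ ,\ )_\ell$ is the Hilbert symbol. Let $u\in\Z_\ell^\times$ be a nonsquare. As $\phi$ is fixed by $n(\ell^{-1}\Z_\ell)$ and $\bar n(\ell\Z_\ell)$, it is fixed by
$$w(u/\ell)w(1/\ell)^{-1}=(u,\ell)_\ell\,d(u).$$
It is also fixed by $d(u)\in J_\ell$. So $\phi=-\phi$.
\end{proof}

\subsection{Hecke operators at $\ell\equiv1\bmod p$}

Let $\ell\equiv 1\bmod p$. Let $K'_\ell$ be the other maximal compact subgroup containing $J_\ell$. The cover splits over it as well. Lift $w=\mat01{-1}0\in K_\ell$ and $w'=\mat0{-1/\ell}\ell0\in K'_\ell$ by the two splittings, and put
$$T_\ell=\sum_{x\bmod\ell}n(x)w,\qquad T'_\ell=\sum_{y\bmod\ell}\bar n(\ell y)w',\qquad
U_\ell=T_\ell T_\ell'=\sum_{z\bmod\ell^2}n(z)ww'.$$
Note that $ww'$ lies over $m(\ell)$.

\begin{lemma}\label{L:hecke}
1. $T_\ell$ and $T_\ell'$ preserve $\MM^{J_\ell}$, and on this space $T_\ell^2=1$ and $T_\ell'^4=1$.

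2. Let $0\ne\phi\in\MM^{J_\ell}$ satisfy $U_\ell\phi=\beta\phi$ with $\beta^4\ne1$. Then $\phi^\circ=(1+T_\ell)\phi$ is nonzero and fixed by $K_\ell$. If $\ell\nmid n$ and $a_n(\phi)=0$, then $a_n(\phi^\circ)=0$.
\end{lemma}

\begin{proof}
The two splittings differ on $J_\ell$ by a character $\eta$ with $\eta^2=1$. So $T_\ell$ and $T'_\ell$ are the standard generators of the Hecke algebras of $SL_2(\F_\ell)$ relative to the characters $1$ and $\eta$ of its Borel subgroup. Such a generator $X$ satisfies $X^2=(\ell-1)X+\ell$ or $X^2=\pm\ell$. As $\ell=1$ in $\overline\F_p$, part 1 follows.

The operator $1+T_\ell$ is the trace from $J_\ell$ to $K_\ell$. By part 1 we have $\beta\ne0$ and $T'_\ell\phi=\beta T_\ell\phi$. So $\phi^\circ=\phi+\beta^{-1}T'_\ell\phi$, which is nonzero because $-\beta$ is not an eigenvalue of $T'_\ell$.

Let $\ell\nmid n$. The vector $w'\phi$ is fixed by $n(\ell^{-1}\Z_\ell)$, so $a_n(w'\phi)=0$. For a unit $y$ we have
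$$\bar n(\ell y)w'=n(1/\ell y)\mat{-1/y}0\ell{-y}$$
in $SL_2(\Q_\ell)$, and any lift of the last matrix acts on $\phi$ by a sign. Hence $a_n(T'_\ell\phi)$ is a multiple of $a_n(\phi)$.
\end{proof}

The next lemma is a variant of a theorem of Bruinier \cite{Br}.

\begin{lemma}\label{L:theta}
Let $D_0>0$, and let $r\nmid D_0$ be a prime with $r\equiv1\bmod Mp$. Let $0\ne\phi\in\MM(M)$ satisfy $(U_r^8+U_r^4+1)\phi=0$. Then $a_n(\phi)\ne0$ for some $n$ prime to $p$ such that $n/D_0$ is not a rational square.
\end{lemma}

\begin{proof}
Let $\MM_0\subset\MM(M)$ be the subspace on which all these $a_n$ vanish, and let $\phi\in\MM_0$. Every exponent of $\phi^{(r)}-\phi^{(r^2)}$ is exactly divisible by $r$, and hence is divisible by $p$. So this element is zero by Lemma~\ref{L:basic}.

It follows that $T'_r\phi=w'\phi^{(r)}$ is fixed by $w'n(r^{-2}\Z_r)w'^{-1}=\bar n(\Z_r)$. Being fixed by $J_r$, it is fixed by $K_r$. Thus $U_r\phi=T_r'\phi\in\MM(M)$. Since $r\equiv1\bmod M$, the coefficient $a_n(U_r\phi)$ is a multiple of $a_{nr^2}(\phi)$, so $U_r\phi\in\MM_0$. Therefore $U_r^4=T_r'^4=1$ on $\MM_0$, and $U_r^8+U_r^4+1$ acts there as $3\ne0$.
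\end{proof}

\subsection{A finite set of discriminants}

Assume (H1). Call $\ell\nmid Np$ a \emph{test prime} if $\ell\equiv1\bmod p$ and $\rb(\Fr_\ell)$ has order $3$. The eigenvalues of $\rb(\Fr_\ell)$ are then the primitive cube roots of unity. Since $SL_2(\F)$ is perfect, there are infinitely many test primes congruent to $1$ modulo any given integer.

\begin{proposition}\label{P:finite}
Let $D_0\in\DD(\Sigma)$. There are $D_1,\dots,D_s\in\DD(\Sigma)$ different from $D_0$, and an integer $M'$ divisible by $4pD_0\cdots D_s$, with the following property. Let $q\equiv1\bmod M'$ be a test prime, and let $h$ be a newform such that

(a) $\rb_h\cong\rb$, and the primes dividing $N_h$ lie in $\Sigma\cup\{q\}$;

(b) the component of $h$ at $q$ is $\pi(\mu,\mu^{-1})$, with $\mu|_{\Z_q^\times}$ of order $p$;

(c) $L(h,D_0,k)\ne0$.

\noindent Then $v(\LL(h,D_i))\le v(\LL(h,D_0))$ for some $i\ge1$.
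\end{proposition}

\begin{proof}
We first choose local vectors at $\ell\in\Sigma$. Congruent representations have the same Swan conductor, so (a) bounds the conductor of the component $\pi_\ell$ of $h$ in terms of $N$. Let $P_\ell=\int\xi(x)n(x)dx$, where $\xi$ has the characteristic function of $(\Z_\ell^\times)^2$ as its Fourier transform. Then $P_\ell\Theta(\pi_\ell)\ne0$, since $\Theta(\pi_\ell)$ has a $\psi$-Whittaker model.

This subspace contains a nonzero vector of level bounded independently of $h$. Indeed, only finitely many discrete series occur. In a principal series, take the function supported on the open cell whose restriction to $w\,n(\Q_\ell)$ is $\xi(-x)$. Its level is bounded in terms of the conductor. Passing to a nonzero eigencomponent for the preimage of $m(\Z_\ell^\times)$, we obtain a vector $\phi_\ell$. Fix a multiple $M$ of $8$, composed of primes in $\Sigma$, which serves as a level for all these vectors.

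Fix a test prime $r\equiv1\bmod Mp$ not dividing $D_0$. Let $\mathcal V\subset\MM(M)$ consist of the elements which are killed by $U_r^8+U_r^4+1$ and whose exponents are squares in $\Z_\ell^\times$ for all $\ell\in\Sigma$. By Lemmas~\ref{L:basic} and \ref{L:theta}, there are finitely many integers $n_i=D_im_i^2$, prime to $p$ and to $\Sigma$, with $D_i\in\DD(\Sigma)\setminus\{D_0\}$, such that the $a_{n_i}$ have no common zero on $\mathcal V\setminus\{0\}$. Let $M'$ be divisible by $MprD_0\prod n_i$ and by the primes in $\Sigma$. None of these choices depends on $q$ or $h$.

Now let $q$ and $h$ be given. Let $\phi_q\in\ppi(\mu)$ be the function which is supported on the Iwahori orbit of the identity, transforms under $J_q$ by $\mu$, and has $\phi_q(1)=1$. As $\mu^2$ is ramified, it spans its $J_q$-eigenspace, so it is an eigenvector of $U_q$. Evaluating at $1$ shows that the eigenvalue is $q\mu(q)$ times a fourth root of unity. Now $q^{1/2}\mu(q)$ reduces to an eigenvalue of $\rb(\Fr_q)$, and $q^{1/2}$ reduces to $\pm1$. So the eigenvalue reduces to some $\beta$ such that $\beta^4$ has order $3$.

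By (c) and Theorem~\ref{T:W}, there is a nonzero $g\in\mathcal S$ with components $\phi_\ell$ at $\ell\in\Sigma\cup\{q\}$, and spherical components at the other primes. Scale it so that $v(g)=0$, and let $\phi\in\MM$ be its reduction. Since $\mu|_{\Z_q^\times}$ reduces to the trivial character, $\phi$ is fixed by $J_q$, and $U_q\phi=\beta\phi$.

At $r$, the form $g$ lies in the two dimensional space of $J_r$-fixed vectors of an unramified $\ppi(\mu_r)$. There $U_r$ has eigenvalues $r\mu_r(r)^{\pm1}$, up to fourth roots of unity. Their fourth powers reduce to the two primitive cube roots of unity. So $(U_r^8+U_r^4+1)\phi=0$.

Operators at different primes commute. So Lemma~\ref{L:hecke} shows that $\phi^\circ=(1+T_q)\phi$ is a nonzero element of $\mathcal V$. Thus $a_{n_i}(\phi^\circ)\ne0$ for some $i$, and by the same lemma $a_{n_i}(g)$ is a unit. By the Hecke relations, $a_{n_i}(g)$ is a $p$-integral multiple of $a_{D_i}(g)$. Hence
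$$v(a_{D_i}(g))=0\le v(a_{D_0}(g)).$$
Both $D_0$ and $D_i$ are prime to $p$, and are unit squares at all primes of $\Sigma\cup\{q\}$. Part 3 of Theorem~\ref{T:W} gives the result.
\end{proof}

\section{A congruent newform}\label{S:deform}

In this section we assume (H1) and (H2). Let $\g=\mathfrak{sl}(V)$ and $\g^\vee=\mathrm{Hom}(\g,\F(1))$. We use local and global duality in Galois cohomology as summarized in \cite[\S2.3]{DDT}.

\subsection{Local deformation conditions}

For each prime $\ell$ we define a class $\CC_\ell$ of lifts of $\rb|_{G_\ell}$ with determinant $\epsilon$.

\smallskip
(F) For $\ell=p$, take the Fontaine--Laffaille lifts with the Hodge--Tate weights of $\rho_f$. For $k=1$ these are the flat lifts.

(S) Let $\ell\neq p$. Suppose that $\ell\,\|\,N$ and $V^{G_\ell}\ne0$, or that $p$ divides the order of $\rb(I_\ell)$. Then $\rb|_{G_\ell}$ is not scalar, and it is an extension of a character $\eta$ by $\omega\eta$ with $\eta^2=1$. If $\ell\,\|\,N$, we take the unramified $\eta$ that occurs in $\rho_f$. The $\omega\eta$-eigenspace of $V$ is a line $V^+$. Take the lifts that are extensions of $\eta$ by $\epsilon\eta$.

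(M) For all other $\ell$, take the lifts that are trivial on $I_\ell\cap\ker\rb$.
\smallskip

Each class is formally smooth. Its tangent space $N_\ell\subset H^1(G_\ell,\g)$ has dimension $\dim\g^{G_\ell}$ for $\ell\ne p$, and one more for $\ell=p$. In case (M) it is the unramified subspace. See \cite[\S1]{T} for (S) and (M), and \cite[\S2.4.1]{CHT} for (F).

Let $H\subset H^1(G,\g)$ be the Selmer group defined by the $N_\ell$, and $H^\vee\subset H^1(G,\g^\vee)$ the dual Selmer group. As $\rb$ is odd, Wiles's formula gives $\dim H=\dim H^\vee$.

\begin{lemma}[Ramakrishna]\label{L:rigid}
One can make $H=H^\vee=0$ by changing (M) to (S) at finitely many primes $\ell\nmid Np$ with $V^{G_\ell}=0$.
\end{lemma}

\begin{proof}
Let $\Gamma=\rb(G)$. We have $H^1(\Gamma,\g)=H^1(\Gamma,\g^\vee)=0$. For $\F\ne\F_5$ see \cite[Lemma 2.48]{DDT}. For $\F=\F_5$, restrict to the upper unipotent group. On its first cohomology with values in $\g\otimes\det^j$, the element $\mathrm{diag}(x,1)$ acts by $x^{j-2}$, so there are no invariants for $j=0,1$.

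Let $z\in H$ and $z^\vee\in H^\vee$ be nonzero, and choose $\sigma\in G$ with $\rb(\sigma)=\mathrm{diag}(-2,-1)$. On $\ker\rb$, the two classes are homomorphisms whose images span $\g$ and $\g^\vee$. So they induce nonzero homomorphisms to the $\sigma$-coinvariants, which are one dimensional. Two cosets of index at least $p$ cannot cover a group. By Chebotarev's theorem there is therefore a new prime $\ell$ with $\rb(\Fr_\ell)=\rb(\sigma)$ at which both classes are nontrivial.

Here $V^{G_\ell}=0$. The space $H^1(G_\ell,\g)$ is the direct sum of the unramified line and the tangent line of (S), where $\eta(\Fr_\ell)=-1$. Pair a class that satisfies the conditions away from $\ell$ with $z^\vee$. Reciprocity shows that it is unramified at $\ell$. So the new $H$ consists of the classes in the old $H$ that vanish at $\ell$, and it does not contain $z$. Now iterate.
\end{proof}

We make this change, enlarge $\Sigma$ to contain these primes, and put $\DD=\DD(\Sigma)$.

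\subsection{Local conditions for Selmer groups}

For $D\in\DD$ put $V_D=V\otimes\chi_D$. The determinant gives a pairing $V_D\times V_D\to\F(1)$. Let $h$ be a newform with $\rb_h\cong\rb$, and let $A$ be as in \S\ref{S:def}. Since $A^G=0$, the group $\Sel(h,D)[\varpi^j]$ is the subgroup of $H^1(G,A[\varpi^j])$ cut out by the inverse images of the local conditions. These inverse images are their own annihilators.

\begin{lemma}\label{L:local}
There are subspaces $L_\ell\subset H^1(G_\ell,V_D)$, stable under $\mathrm{End}_{G_\ell}(V_D)$, with the following property. Suppose that $\rho_h|_{G_\ell}\in\CC_\ell$, or that $\ell\ne p$ and $V_D^{G_\ell}=0$. Suppose that $p\in\varpi^j\oo$. Then any isomorphism of $\oo[G_\ell]$-modules $A[\varpi^j]\cong V_D\otimes_\F\oo/\varpi^j$ carries the local condition to $L_\ell\otimes\oo/\varpi^j$.
\end{lemma}

\begin{proof}
It suffices to describe the condition functorially in terms of the finite module $A[\varpi^j]$. At $p$ it consists of the Fontaine--Laffaille extensions \cite[Lemma 4.5]{BK}, \cite[\S2.1]{DFG}, and the Fontaine--Laffaille functor is fully faithful.

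Let $\ell\ne p$. If $V_D^{G_\ell}=0$, then all cohomology of $A[\varpi^j]$ vanishes, by duality and the Euler characteristic formula. Otherwise, by (H2), either $A$ is unramified or we are in case (S) with $\ell\,\|\,N$. If $A$ is unramified, the condition is the unramified one.

In case (S), the character $\chi_D$ is trivial on $G_\ell$. Let $A^+\subset A$ be the divisible submodule with character $\epsilon\eta$. The monodromy of $\rho_h$ is nonzero, because the local component of $h$ is generic. Over the field cut out by $\eta$, the connecting map from $A/A^+$ to $H^1(A^+)\cong\oo\otimes\Q_p/\Z_p$ is therefore onto. Hence $H^1(G_\ell,A^+)\to H^1(G_\ell,A)$ is zero, and the local condition contains the image of $H^1(G_\ell,A^+[\varpi^j])$. That image is its own annihilator, so the two are equal. Finally, any isomorphism as in the statement carries $A^+[\varpi^j]$ onto the $\omega\eta$-eigenspace $V^+\otimes\oo/\varpi^j$.
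\end{proof}

Let $\Sel(V_D)\subset H^1(G,V_D)$ be defined by the $L_\ell$, and let $d(D)$ be its dimension. The lemma applies to $h=f$ at every prime, so $d(D)=\dim\Sel(f,D)[\varpi]$.

\subsection{Prescribing the Cassels--Tate pairings}

\begin{proposition}\label{P:deform}
Let $D_0,\dots,D_s\in\DD$ be distinct, with $d(D_0)$ even, and let $M'\ge1$. There are a test prime $q\equiv1\bmod M'$ and an admissible newform $h$ which satisfy (a) and (b) of Proposition~\ref{P:finite}, such that for a suitable $\oo$
$$\mathrm{length}_\oo\Sel(h,D_0)=d(D_0),\qquad \mathrm{length}_\oo\Sel(h,D_i)\ge2d(D_i)\quad(i\ge1).$$
Moreover $\dim\Sel(h,D_i)[\varpi]=d(D_i)$ for all $i$.
\end{proposition}

\begin{proof}
Write $V_i=V_{D_i}$. Let $G'\subset G$ be the common kernel of $\rb$ and the $\chi_{D_i}$.

\emph{Step 1: independence of the Selmer classes.} The group $G/G'$ has a central element acting by $-1$ on each $V_i$. So restriction to $G'$ is injective on $H^1(G,V_i)$. The $\F_p$-span of $SL_2(\F)$ is $M_2(\F)$. So the $V_i$ are pairwise non-isomorphic simple $\F_p[G]$-modules with endomorphism ring $\F$. It follows that the evaluation map
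\begin{equation}\label{E:onto}
G'\longrightarrow\bigoplus_i\mathrm{Hom}_\F(\Sel(V_i),V_i)
\end{equation}
is onto. Indeed, a proper submodule of the target is killed by evaluation at a nonzero element of some $\Sel(V_i)$.

Choose a finite set of primes $\Sigma'$ containing $\Sigma$, $p$ and the divisors of the $D_i$. By Chebotarev's theorem we may take it so large that no nonzero class in any $\Sel(V_i)$ is trivial at all its primes. Let $G_{\Sigma'}$ be the Galois group of the maximal extension unramified outside $\Sigma'$ and $\infty$. By Poitou--Tate duality, a locally trivial class in $H^2(G_{\Sigma'},V_i)$ is zero, and this remains true for larger sets of primes. Since $H=0$, the same holds for $H^2(G_{\Sigma'},\g^\vee)$.

\emph{Step 2: the choice of $q$.} Choose $\sigma_0$ in the closed commutator subgroup of $G$ such that $\rb(\sigma_0)$ has order $3$. Replacing it by its $3$-part, we may assume that it generates a pro-$3$ group. Every cocycle with values in a $p$-torsion module is a coboundary on this group. Fix a basis of each $\Sel(V_i)$, represented by cocycles that vanish at $\sigma_0$. Let $X$ span the line $\g^{\sigma_0}$. Evaluation at $X$ identifies $\g^\vee/(\sigma_0-1)\g^\vee$ with $\F$.

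Define a symmetric equivariant product $V_i\times V_i\to\g^\vee$ by
$$(u\cdot u')(Y)=\det(Yu,u').$$
Let $x,y$ be two of the basis cocycles of $\Sel(V_i)$. For $Y\in\g^{G_\ell}$, the classes $Yx$ and $y$ lie in the isotropic space $L_\ell$. By local duality, $x\cup y\in H^2(G_{\Sigma'},\g^\vee)$ is therefore locally trivial, and so it is zero. Choose a cochain $\beta=\beta_{x,y}$ on $G_{\Sigma'}$ with $d\beta=x\cup y$, that is,
\begin{equation}\label{E:beta}
\beta(\gamma\gamma')=\beta(\gamma)+\gamma\beta(\gamma')-x(\gamma)\cdot\gamma y(\gamma').
\end{equation}
It is a cocycle on the group generated by $\sigma_0$, so $\beta(\sigma_0)(X)=0$. For $\gamma,\gamma'\in G'$, equation (\ref{E:beta}) gives
\begin{equation}\label{E:comm}
\beta([\gamma,\gamma'])=x(\gamma')\cdot y(\gamma)-x(\gamma)\cdot y(\gamma').
\end{equation}

Let $x_1,\dots,x_{2m}$ be the basis of $\Sel(V_0)$. Pick $u,u'$ with $(u\cdot u')(X)=1$. By (\ref{E:onto}) there are $\gamma_1,\dots,\gamma_{2m}\in G'$ such that $x_j(\gamma_j)$ is $u$ for odd $j$ and $u'$ for even $j$, while every other basis cocycle, for every $i$, vanishes at $\gamma_j$. Put
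$$\sigma=[\gamma_1,\gamma_2]\cdots[\gamma_{2m-1},\gamma_{2m}]\,\sigma_0.$$
Cocycles with values in $V_i$ or $\g^\vee$ take the same value at $\sigma$ as at $\sigma_0$. By (\ref{E:beta}) and (\ref{E:comm}), the matrix
$$B_i=\big(\beta_{x,y}(\sigma)(X)\big)_{x,y}$$
is nondegenerate for $i=0$ and zero for $i\ge1$.

Choose $q\notin\Sigma'$, and a decomposition group at $q$, with $\Fr_q$ close enough to $\sigma$. Then $q\equiv1\bmod M'$ is a test prime. The basis cocycles vanish on $G_q$, and $\beta_{x,y}(\Fr_q)=\beta_{x,y}(\sigma)$. Every class in the finite group $H^1(G_{\Sigma'},\g^\vee)$ is trivial at $q$. Finally $V_i^{G_q}=0$, so $V_i$ has no cohomology at $q$.

\emph{Step 3: the newform $h$.} Enlarge $\F$ to contain the cube roots of unity, and extend scalars everywhere. Let $\oo=W(\F)[\zeta_p]$ and $\varpi=\zeta_p-1$. Then $\oo/\varpi^2=\F[\varepsilon]$, with $\varepsilon$ the image of $\varpi$.

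Replace $\CC_q$ by the class of lifts $\chi\oplus\epsilon\chi^{-1}$ in which $\chi$ lifts a fixed constituent of $\rb|_{G_q}$, and $\chi|_{I_q}$ is a fixed character $I_q\to\oo^\times$ of order $p$. This class is formally smooth over $\oo$, and its tangent space is still the unramified line. So $H=H^\vee=0$ still holds.

We lift $\rb$ modulo successive powers of $\varpi$, as in \cite{R}, \cite[\S1]{T}. At each step the obstruction is locally trivial, and hence zero because $H^\vee=0$. For the same reason, a global class moves the lift into all the $\CC_\ell$. The limit $\rho:G\to GL_2(\oo)$ is crystalline at $p$ with Fontaine--Laffaille weights, and its reduction is modular with image containing $SL_2(\F_p)$. Such a representation is modular \cite{DFG}, so $\rho=\rho_h$ for a newform $h$. By local--global compatibility, $h$ is admissible and satisfies (a) and (b). Lemma~\ref{L:local} gives $\Sel(h,D_i)[\varpi]=\Sel(V_i)$.

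Write $\rho\equiv(1+\varepsilon c)\rb\bmod\varpi^2$. The class of the cocycle $c$ lies in $N_\ell$ for $\ell\ne q$, and it is ramified at $q$. All of $H^1(G_{\Sigma'},\g^\vee)$ is trivial at $q$. By Poitou--Tate duality, there is therefore a class $c'\in H^1(G_{\Sigma'\cup\{q\}},\g)$ which is trivial at every prime of $\Sigma'$ and such that $c-c'$ is unramified at $q$. Then $c-c'\in H=0$. So for each $\ell\in\Sigma'$ we have
$$c|_{G_\ell}=db_\ell\quad\text{with } b_\ell\in\g.$$

\emph{Step 4: the pairing.} Fix $i$, and let $A$ be the module attached to $h$ and $D_i$. Then $A[\varpi^2]$ is $V_i\oplus\varepsilon V_i$, with the action twisted by $1+\varepsilon c$. For a basis cocycle $x$, the class $c\cup x$ is locally trivial. By Step 1 we have $c\cup x=-dx'$ for a cochain $x'$ on $G_{\Sigma'\cup\{q\}}$. So $x+\varepsilon x'$ is a cocycle with values in $A[\varpi^2]$ which lifts $x$.

For $\ell\in\Sigma'$, the map $1+\varepsilon b_\ell$ is a $G_\ell$-isomorphism from $A[\varpi^2]$ to $V_i\otimes\F[\varepsilon]$. It carries our cocycle to $x+\varepsilon z_\ell$, where $z_\ell=x'+b_\ell x$. By Lemma~\ref{L:local}, $x$ lifts to $\Sel(h,D_i)[\varpi^2]$ exactly when a global class moves each $z_\ell$ into $L_\ell$. By Poitou--Tate duality, this happens exactly when
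$$B(x,y):=\sum_{\ell\in\Sigma'}\inv_\ell(z_\ell\cup y)$$
vanishes for all $y\in\Sel(V_i)$. The criterion extends linearly to all $x\in\Sel(V_i)$.

To compute $B$ on basis cocycles, consider the $2$-cochain
$$\Xi=x'\cup y-c\cup\beta_{x,y}$$
with values in $\F(1)$. Both terms have coboundary $-c\cup x\cup y$, so $\Xi$ is a cocycle. At $\ell\in\Sigma'$ we have $c\cup\beta=d(b_\ell\cup\beta)-b_\ell x\cup y$, so $\Xi$ is cohomologous to $z_\ell\cup y$. On $G_q$ the cocycles $x$ and $y$ vanish, so $\beta$ is an unramified cocycle and $\Xi=-c\cup\beta$. Global reciprocity gives
$$B(x,y)=\inv_q(c\cup\beta_{x,y})=\kappa\,\beta_{x,y}(\sigma)(X).$$
The constant $\kappa$ is independent of $x$ and $y$. It is nonzero, because $c$ is ramified at $q$ and the ramified quotient of $H^1(G_q,\g)$ is a line dual to $\g^\vee/(\sigma-1)\g^\vee$.

Thus $B=\kappa B_i$. For $i=0$ no nonzero class lifts, so $\Sel(h,D_0)$ is killed by $\varpi$ and has length $d(D_0)$. For $i\ge1$ every class lifts, so $\Sel(h,D_i)[\varpi^2]$ has length $2d(D_i)$.
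\end{proof}

\section{Proof of the main results}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:selmer}]
Enlarge $\Sigma$ as in \S\ref{S:deform}. By Theorem~\ref{T:W}, applied with $\Sigma\cup\{p\}$, some $D\in\DD$ has $L(f,D,k)\ne0$. For this $D$, the number $d(D)$ is even, by (BK) and (\ref{E:parity}). Choose $D_0\in\DD$ so that $d(D_0)$ is the least even value of $d$ on $\DD$.

Proposition~\ref{P:finite} gives $D_1,\dots,D_s$, which we may take distinct, and $M'$. Proposition~\ref{P:deform} then gives $q$ and $h$. As $\Sel(h,D_0)$ is finite, (BK) shows that $L(h,D_0,k)\ne0$. Hence, for some $i\ge1$,
$$v(\LL(h,D_i))\le v(\LL(h,D_0)).$$
The characters $\chi_{D_0}$ and $\chi_{D_i}$ are trivial at all primes dividing $N_h$, so the two twists have the same $t_\ell$. By (BK),
$$2d(D_i)\le\mathrm{length}_\oo\Sel(h,D_i)\le\mathrm{length}_\oo\Sel(h,D_0)=d(D_0).$$
In particular $\Sel(h,D_i)$ is finite, so $d(D_i)$ is even by (\ref{E:parity}). Then $d(D_i)\ge d(D_0)$ by the choice of $D_0$. This forces $d(D_0)=0$, that is, $\Sel(f,D_0)=0$.

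For any prime $D^*\in\DD(\Sigma)$, the newform $f\otimes\chi_{D^*}$ satisfies the hypotheses again. Applying the result to it, with $\Sigma\cup\{D^*\}$, we find a multiple of $D^*$ in $\DD(\Sigma)$ with trivial Selmer group. So there are infinitely many such twists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
Let $v(g_S)=0$. By (\ref{E:BM}) and (\ref{E:conj}), equation (\ref{E:delta}) holds on $\Delta_S$ with
$$\delta_S=v(g_S^*)-v\Big(\Omega_f^\pm\frac{\langle g_S,g_S\rangle}{\langle f,f\rangle}\prod_{\ell\in S}\frac{\ell}{\ell+1}\Big).$$
Let $\Delta'_S$ be the set of $D\in\Delta_S$ prime to $Np$. For such $D$, condition (BK) gives
\begin{equation}\label{E:compare}
2v(c(|D|))=\lambda(f,D)+\sum_{\ell\in S}e_\ell-\delta_S.
\end{equation}
We show that both $v(c(|D|))$ and $\lambda(f,D)$ have minimum $0$ on $\Delta'_S$. Then $\delta_S=\sum_{\ell\in S}e_\ell$, and all three assertions follow.

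Start with the reduction $\phi\in\MM$ of $g_S$. For each $\ell\mid N$ outside $S$ in turn, replace $\phi$ by $\phi-\phi^{(\ell)}$. This preserves Iwahori invariance at the other primes. So the result is nonzero, by part 3 of Lemma~\ref{L:basic}. By part 2 of that lemma and \S\ref{S:gS}, some $c(n)$ with $n$ prime to $Np$ is a unit.

As $g_S$ is in the Kohnen space, $(-1)^{k+|S|}n=Dm^2$ with $D$ fundamental. The Hecke relations, including Kohnen's relation at $2$ \cite{Ko}, \cite{HI}, show that $c(n)$ is a $p$-integral multiple of $c(|D|)$. So $c(|D|)$ is a unit, and $D\in\Delta'_S$.

Next fix $D^*\in\Delta'_S$ and put $f^*=f\otimes\chi_{D^*}$. Its root number is
$$(-1)^k\,\mathrm{sgn}(D^*)\prod_{\ell\mid N}w_\ell\chi_{D^*}(\ell)=+1.$$
It inherits (H1) and (BK). It also satisfies (H2). At $\ell\mid D^*$ its residual representation has no inertia invariants. At $\ell\in S$ that representation is not scalar. At the other $\ell\mid N$ it has a nontrivial character as a quotient. Theorem~\ref{T:selmer} now gives a positive $D$ with $\Sel(f^*,D)=0$. Then $D^*D\in\Delta'_S$ and $\lambda(f,D^*D)=0$.
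\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We check the hypotheses of Theorem~\ref{T:general}. There is no cusp form of weight $2$ and level $1$. By level lowering \cite{Ri}, $\rb$ is therefore ramified at some $\ell\mid N$. So (BK) holds by Theorem~\ref{T:KSU}.

The image of $\rb$ is irreducible and contains an element of order $p$. By Dickson's theorem, after conjugation it contains $SL_2(\F)$ and lies in $\overline\F_p^\times GL_2(\F)$ for some $\F$. This gives a character $G\to\overline\F_p^\times/\F^\times$, which is trivial on elements whose trace lies in $\F^\times$. The image of each inertia group is generated by elements with eigenvalues $1$ and $a$, where $a\in\F_p^\times$ and $a\ne-1$. Thus the character is unramified at all primes, and so it is trivial. This is (H1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:curve}]
In the semistable case, level lowering again gives a ramified prime of multiplicative reduction. So in all cases (BK) holds, and (H1) holds with $\F=\F_p$.

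Let $N$ be the conductor of $E$. Choose $D^*$ prime to $Np$ so that $E^{D^*}$ is nonsplit at each multiplicative prime, and choose its sign so that the root number is $+1$. At an additive prime, $E^{D^*}[p]$ has no inertia invariants because $p\ge5$. So (H2) holds for $E^{D^*}$.

Theorem~\ref{T:selmer} gives infinitely many twists with trivial $p$-Selmer group and no split multiplicative prime. Their Tamagawa numbers are at most $4$. The $p$-part of the Birch and Swinnerton-Dyer formula \cite{Sk} completes the proof.
\end{proof}

\end{document}
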